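\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\M{\widetilde M}
\newcommand\orb{\mathcal O}
\newcommand\fs{\mathcal F^s}
\newcommand\fu{\mathcal F^u}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cE{\mathcal E}
\newcommand\Conj{\mathrm{CCl}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\li}{li}

\title[A prime orbit theorem for free homotopy classes]{A prime orbit theorem for free homotopy classes of Anosov flows}
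\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the conjugacy classes represented by periodic orbits of period at most $t$ of an Anosov flow on a closed $3$-manifold $M$. For a mixing flow of entropy $h$, their number is asymptotic to $c\,e^{ht}/ht$, with a power saving error term when the flow is smooth. The constant $c$ is $1$ unless $M$ is finitely covered by a Seifert manifold. This sharpens the theorem of Barthelm\'e and Fenley, which gave the exponential rate. We obtain it by describing, without assuming transitivity, the free homotopy classes of all but an exponentially small proportion of the orbits. We also prove the optimal uniform bound $O(t)$ for the number of orbits of period at most $t$ in one class, and we show that an infinite class grows either exactly linearly or exactly logarithmically.
\end{abstract}

\maketitle

\section{Introduction}

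The periodic orbits of a mixing Anosov flow obey the same law as the prime numbers. By a theorem of Margulis \cite{Margulis}, the number $\pi(t)$ of orbits of period at most $t$ is asymptotic to $e^{ht}/ht$, where $h$ is the topological entropy. Bowen \cite{Bowen} and Parry and Pollicott \cite{PP} treated basic sets of Axiom A flows. For smooth mixing Anosov flows in dimension three, Tsujii and Zhang \cite{TZ} obtained a power saving error term.

One may ask how much of this count survives when freely homotopic orbits are identified. Let $\Conj(t)$ be the set of conjugacy classes of the fundamental group that are represented by a periodic orbit of period at most $t$.

\begin{question}[Plante, Thurston \cite{PT}]
For a codimension one Anosov flow, does $\sharp\Conj(t)$ grow exponentially?
\end{question}

The difficulty is that a class can contain many orbits. Fenley \cite{Fen94} found flows on hyperbolic $3$-manifolds for which the class of every periodic orbit contains infinitely many. Barthelm\'e and Fenley \cite{BF} answered the question in dimension three by estimating the number $N_\alpha(t)$ of orbits of period at most $t$ freely homotopic to an orbit $\alpha$. Their bounds, uniform in $\alpha$, are $O(t)$ on graph manifolds, $O(\sqrt t\log t)$ on hyperbolic manifolds, and $\exp(O(\sqrt t\log t))$ in general. It follows that
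\[
\pi(t)\exp\bigl(-O(\sqrt t\log t)\bigr)\le\sharp\Conj(t)\le\pi(t),
\]
so the exponential growth rate is $h$. They point out that their estimates give no asymptotic formula, even on hyperbolic manifolds.

In this article we prove the asymptotic formula, and we find the optimal bounds for $N_\alpha(t)$. The two results have independent proofs. Since $N_\alpha(t)$ can be unbounded, the first requires an understanding of typical classes rather than of the largest ones.

All our results concern dimension three. Fenley, Mann and Potrie \cite{FMP} recently constructed codimension one Anosov flows in dimension four that are not suspensions, so the question has content in higher dimensions too. We do not answer it there: our arguments use that the orbit space is a plane.

\subsection{Statement of results}

Let $\phi$ be an Anosov flow of topological entropy $h$ on a closed connected $3$-manifold $M$. Periodic orbits are prime and are oriented by the flow. In contrast with \cite{BF}, we do not identify a class with its inverse, since this would affect the constants. Let $M_0\to M$ be the smallest cover on which both weak foliations are transversely orientable. Its degree $d_0$ is $1$, $2$ or $4$, and $M_0$ is orientable. A \emph{piece} of $M_0$ is a piece of its JSJ decomposition, possibly $M_0$ itself.

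\begin{thmintro}\label{A}
We have $\sharp\Conj(t)\asymp e^{ht}/t$, and there is $\delta>0$ such that the following hold.
\begin{enumerate}
\item If $\phi$ is transitive and $M_0$ is not Seifert fibered, or if $M_0$ has no Seifert piece, then
\[
\sharp\Conj(t)=\pi(t)+O(e^{(h-\delta)t}).
\]
\item If $\phi$ is topologically mixing, then
\[
\sharp\Conj(t)\sim c\,\frac{e^{ht}}{ht},\qquad c=1-\frac1{d_0}\Bigl(1-\frac1k\Bigr),
\]
where $k$ is a positive integer, equal to $1$ unless $M_0$ is Seifert fibered. If moreover $\phi$ is $C^\infty$, then
\[
\sharp\Conj(t)=c\,\li(e^{ht})+O(e^{(h-\delta)t}).
\]
\end{enumerate}
\end{thmintro}

Here $\li(y)=\int_2^y du/\log u$. Every value of $k$ occurs, for the $k$-fold fiberwise covers of geodesic flows. Theorem \ref{thm:precise} gives the formula for an arbitrary flow, transitive or not. The source of these formulas is the next result. Call a periodic orbit \emph{untwisted} if its stable and unstable leaves are both annuli. A twisted orbit is always alone in its class (Lemma \ref{lem:twisted}).

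\begin{thmintro}\label{B}
There are $\delta>0$, a set $\cE$ of periodic orbits with $O(e^{(h-\delta)t})$ elements of period at most $t$, and an integer $k_\Lambda\ge1$ for each basic set $\Lambda$, with the following property. If $\alpha\subset\Lambda$ is an untwisted periodic orbit not in $\cE$, then $\alpha$ is a shortest orbit in its class, and this class contains exactly $k_\Lambda$ orbits not in $\cE$. These all lie in $\Lambda$ and have the same period.

If $k_\Lambda>1$, then $M_0$ has a Seifert piece. If in addition $\phi$ is transitive, then $M_0$ is Seifert fibered.
\end{thmintro}

Barthelm\'e, Frankel and Mann \cite{BFM} proved that, for a transitive flow that is not $\R$-covered, the corners of lozenges are nowhere dense. Barthelm\'e, Bonatti and Mann \cite{BBM} have a similar result for attractors and repellers. In those cases Theorem \ref{B} follows quickly from Kifer's large deviation estimate \cite{Kifer}, which was already used in \cite{BF}. The new cases are the skewed $\R$-covered flows, where every orbit is a corner, and the basic sets of saddle type.

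To treat them we use an intersection number for periodic orbits, modeled on Bonahon's \cite{Bonahon}. A related linking pairing appears in the work of Marty \cite{Marty}. Our number is invariant under the map $\eta$ that sends one corner of a lozenge to the other. From this we deduce that $\alpha$ and $\eta^j\alpha$ can both be close to the measure of maximal entropy only if $\eta^j$ preserves all periods. The conclusion is reminiscent of the theorem of Kapovich, Schupp and Shpilrain \cite{KSS} that a generic element of a free group is shortest in its automorphic orbit.

We now turn to a single class. When $M=M_0$, we say that a class is
\begin{itemize}
\item of \emph{Seifert type} if it has a representative in a Seifert piece or in a JSJ torus;
\item of \emph{graph type} if it is not of Seifert type but has a representative disjoint from the hyperbolic pieces;
\item of \emph{hyperbolic type} otherwise.
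\end{itemize}

\begin{thmintro}\label{C}
There is a constant $C$ such that $N_\alpha(t)\le Ct$ for every periodic orbit $\alpha$ and every $t\ge2$. If $M=M_0$, then moreover $N_\alpha(t)\le C$ for classes of Seifert type, and $N_\alpha(t)\le C\log t$ for classes of hyperbolic type.
\end{thmintro}

\begin{thmintro}\label{D}
Suppose that $M=M_0$ and that the class of $\alpha$ contains infinitely many orbits. As $t\to\infty$, we have $N_\alpha(t)\asymp t$ if the class is of graph type, and $N_\alpha(t)\asymp\log t$ otherwise.
\end{thmintro}

Infinite classes of both kinds exist (Remark \ref{rem:sharp}), so Theorem \ref{C} is optimal. The logarithmic lower bound in Theorem \ref{D} is from \cite{BF}. So is the matching upper bound when $M$ is hyperbolic, with a constant depending on the class. For classes entering a hyperbolic piece of a toroidal manifold, the bound in \cite{BF} was $O_\alpha(\sqrt t)$.

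\subsection{Structure of the paper}

Section \ref{sec:background} collects background material and recasts lozenges in terms of a binary relation on the orbit space. Section \ref{sec:typical} describes the classes of typical orbits. Section \ref{sec:strings}, which is independent of it, estimates periods along strings of lozenges. The four theorems are deduced in Section \ref{sec:counting}.

\section{Background and preliminary results}\label{sec:background}

\subsection{The orbit space}

The flow $\phi$ is generated by a $C^1$ vector field. Put $\Gamma=\pi_1(M)$ and $\Gamma_0=\pi_1(M_0)$. Let $\orb$ be the space of orbits of the lifted flow on $\M$. For $x,y\in\orb$, we write $\dist(x,y)$ for the minimal distance between the two orbits in $\M$. The letter $C$ denotes a constant that may change from line to line.

The following facts are standard \cite{Bar95a,Fen94,BM}. The space $\orb$ is a plane, and $\M\to\orb$ is a trivial $\R$-bundle. The weak foliations project to transverse foliations $\fs,\fu$ by properly embedded lines. A stable and an unstable leaf meet at most once.

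A point $x\in\orb$ has nontrivial stabilizer exactly when it projects to a periodic orbit, and we then call $x$ \emph{periodic}. The stabilizer is generated by the element $g_x$ that moves the orbit forward by its period $l(x)$. This element expands $\fs(x)$ and contracts $\fu(x)$. In particular, the fixed points of a nontrivial element are isolated. A leaf with nontrivial stabilizer contains a periodic point, and \emph{no leaf contains two periodic points}.

Two periodic orbits are freely homotopic if and only if they have lifts $x,y$ with $g_x=g_y$. An orbit is untwisted if and only if $g_x\in\Gamma_0$.

\begin{lemma}\label{lem:twisted}
A twisted orbit is not freely homotopic to any other periodic orbit.
\end{lemma}

\begin{proof}
A second fixed point of $g_x$ would lie in one of the four components of $\orb\smallsetminus(\fs(x)\cup\fu(x))$. But $g_x\notin\Gamma_0$ preserves none of these quadrants.
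\end{proof}

\begin{convention}
From here until the end of Section \ref{sec:strings}, we assume that $M=M_0$. We orient both foliations of $\orb$, and we picture stable leaves as pointing east and unstable leaves as pointing north.
\end{convention}

A \emph{rectangle} is a disc in $\orb$ bounded by two stable and two unstable arcs. It is foliated as a product. Its interior is an \emph{open rectangle}.

\subsection{Basic sets and their periodic orbits}\label{ss:basic}

We refer to \cite{Bowen,FH} for the facts in this subsection. Let $\Lambda$ be a basic set that is not a single orbit, and let $X\subset\orb$ be its lift. The set $X$ is closed, $\Gamma$ acts topologically transitively on it, and periodic points are dense in it. Since there are no cycles among basic sets, we have the following.
\begin{enumerate}
\item[(B1)] If $y,y'\in X$, then $\fs(y)\cap\fu(y')\subset X$.
\item[(B2)] If $y\in X$ and a periodic point $y'$ are opposite vertices of a rectangle, then $y'\in X$.
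\end{enumerate}

The entropy $h_\Lambda$ of $\Lambda$ is positive, and $h=\max_\Lambda h_\Lambda$. The number $\pi_\Lambda(t)$ of orbits in $\Lambda$ of period at most $t$ satisfies $\pi_\Lambda(t)\asymp e^{h_\Lambda t}/t$. The unique measure of maximal entropy $\mu$ of $\Lambda$ lifts to $\hat\mu\otimes dt$, where $\hat\mu$ is a $\Gamma$-invariant Radon measure on $\orb$. The measure $\hat\mu$ has support $X$ and vanishes on every leaf.

If an open rectangle $R$ contains a periodic point $x\in X$, then
\begin{equation}\label{eq:gibbs}
\hat\mu(R\cap g_x^{\pm r}R)\asymp e^{-rh_\Lambda l(x)}\qquad(r\to+\infty).
\end{equation}
Indeed, write $R=I\times J$ with $I\subset\fs(x)$ and $J\subset\fu(x)$, so that $R\cap g_x^rR=I\times g_x^rJ$. When $R$ is small, this is the set of orbits that follow $x$ during $r$ periods, and \eqref{eq:gibbs} is the Gibbs property of $\mu$. In general, translating by a fixed power of $g_x$ makes both factors small for large $r$. The sign does not matter, since $\hat\mu$ is invariant.

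For a periodic orbit $\alpha$, let $\hat\alpha\subset\orb$ be the set of its lifts, and let $\delta_\alpha$ be the invariant probability measure on $\alpha$. For every compact set $K\subset\orb$, there is $C_K$ such that
\begin{equation}\label{eq:compact}
\sharp(\hat\alpha\cap K)\le C_K\,l(\alpha)\quad\text{for all }\alpha.
\end{equation}
For orbits in $\Lambda$, we write $\alpha_n\to\mu$ if $\delta_{\alpha_n}\to\mu$ weakly. In that case
\begin{equation}\label{eq:conv}
\sharp(\hat\alpha_n\cap R)/l(\alpha_n)\longrightarrow\hat\mu(R)\quad\text{for every open rectangle }R.
\end{equation}

A set of periodic orbits of $\Lambda$ is \emph{large} if it contains every $\alpha$ for which $\delta_\alpha$ lies in some given neighborhood of $\mu$. Finite intersections of large sets are large. If an open set $V\subset\orb$ meets $X$, then the orbits of $\Lambda$ with a lift in $V$ form a large set. Kifer's upper bound, together with the uniqueness of $\mu$ and the upper semicontinuity of entropy, gives the following.

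\begin{theorem}[Kifer \cite{Kifer}]\label{thm:kifer}
If $\cU$ is large, then for some $\delta>0$ only $O(e^{(h_\Lambda-\delta)t})$ orbits of $\Lambda$ of period at most $t$ lie outside $\cU$.
\end{theorem}

In particular, there are sequences $\alpha_n\to\mu$.

\subsection{Lozenges}

Write $x\prec y$ if $x$ and $y$ are the southwest and northeast vertices of a rectangle, and let $R(x,y)$ be its interior. This relation is open and $\Gamma$-invariant, but it need not be transitive. When $a\prec b$, we have
\[
R(a,b)=\{z: a\prec z\prec b\}.
\]
Indeed, if $a\prec z\prec b$, then both leaves of $z$ separate $a$ from $b$, so both cross the rectangle.

Put $Q^+(x)=\{z:x\prec z\}$ and $Q^-(x)=\{z:z\prec x\}$. If $Q^+(x)=Q^-(y)$, this set is called a \emph{positive lozenge} with \emph{corners} $x$ and $y$, and we write $y=\eta x$. Thus $\eta$ is a partially defined injective map that commutes with $\Gamma$. \emph{Negative} lozenges are defined in the same way after reversing the orientation of one foliation.

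These are the usual lozenges of \cite{Fen94,Fen95}. The closure of a positive lozenge is a properly embedded square, foliated as a product, with its northwest and southeast vertices missing. Its sides are half-leaves, and the two leaves that run to a missing vertex are disjoint. If $x$ is periodic, then $g_{\eta x}=g_x^{-1}$, and $g_x$ moves each point of the lozenge monotonically from the northwest missing vertex to the southeast one.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item If $\eta x$ and $\eta x'$ are defined, then $x\prec x'$ if and only if $\eta x\prec\eta x'$.
\item Let $a\prec b$, let $x,x'\in R(a,b)$ be periodic, and suppose that $\eta$ is defined at all four points. If $x$ is northwest of $x'$ in $R(a,b)$, then $\eta x$ is southeast of $\eta x'$ in $R(\eta a,\eta b)$.
\item A point of a positive lozenge is not a corner of a negative lozenge, and vice versa.
\item The action of $\Gamma$ on $\{(x,y):x\prec y\}$ is free and properly discontinuous.
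\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both statements are equivalent to $x'\prec\eta x$.

(2) By (1), the points $\eta x$ and $\eta x'$ lie in $R(\eta a,\eta b)$ and are not related by $\prec$. The eastern half of $\fs(x)$ enters the lozenge $Q^+(x')$ through its western side, so it leaves through $\fu(\eta x')$. Hence $\fu(\eta x')$ meets the southern side of $Q^+(x)$, and therefore also its northern side, which is the western half of $\fs(\eta x)$. So $\eta x'$ is west of $\eta x$. The two points do not share a leaf, so $\eta x'$ is northwest of $\eta x$.

(3) This is \cite[Lemma 2.18]{BF}; see also \cite[Lemma 2.29]{BFM}. If $z\in Q^+(x)=Q^-(y)$, then the disjoint leaves $\fu(x)$ and $\fs(y)$ would both cross any lozenge northwest of $z$ with corner $z$, so they would meet. The other cases are symmetric.

(4) Choose a metric for which the flow strictly expands strong unstable leaves. Let $w$ be the northwest vertex of $R(x,y)$. There is a unique point of the orbit $x$ whose distance to the orbit $w$, along its strong unstable leaf, equals $1$. This defines a continuous equivariant map from the set of pairs to $\M$.
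\end{proof}

\begin{theorem}[Fenley \cite{Fen95,Fen98}]\label{thm:chain}
If a nontrivial element of $\Gamma$ fixes two points $x,y\in\orb$, then there is a sequence $x=x_0,\dots,x_n=y$ in which consecutive points are the corners of a lozenge.
\end{theorem}

In particular, all points of $\Fix(g_x)$ have the same stabilizer.

A \emph{string} is a sequence $(x_i)$ of periodic points, indexed by an interval of $\Z$, such that $x_{i+1}=\eta x_i$ for some choice of orientations of the foliations. We use three facts from Proposition 2.25, Lemma 2.27 and Theorem 6.1 of \cite{BF}.
\begin{enumerate}
\item[(S1)] There is $n_0$ such that, for every periodic $x$, the orbits in the class of $x$ or in its inverse are the projections of at most $n_0$ strings in $\Fix(g_x)$. A string may be a single point here. For all but finitely many classes, $\Fix(g_x)$ is itself a string.
\item[(S2)] The leaves $\fs(x_i)$ bound nested half-planes, and no unstable leaf meets both $\fs(x_i)$ and $\fs(x_{i+2})$. These two leaves are therefore a definite distance apart in $\M$, and $\dist(x_i,x_j)\ge a_0|i-j|$ for a uniform $a_0>0$.
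\item[(S3)] If $x_0$ has the least period in the string, then $l(x_i)\le Cl(x_0)e^{C|i|}$, with $C$ uniform.
\end{enumerate}
By (S1), an infinite class gives a string $(x_i)_{i\ge0}$ that projects to pairwise distinct orbits. By (S2), an element of $\Gamma$ that shifts a bi-infinite string nontrivially has no fixed point. Indeed, it shifts the half-planes, whose union is $\orb$ and whose intersection is empty.

\subsection{The JSJ decomposition}\label{ss:jsj}

A \emph{wall} is a lift to $\M$ of a JSJ torus. We use the following results; \cite{AFW} is a general reference.
\begin{enumerate}
\item[(J1)] A nonabelian centralizer of a nontrivial element of $\Gamma$ is conjugate into the fundamental group of a Seifert piece \cite[\S2.5]{AFW}.
\item[(J2)] If $M$ has a hyperbolic piece, then $\Gamma$ is hyperbolic relative to the groups of the maximal connected unions of Seifert pieces and of the JSJ tori that are adjacent to no Seifert piece \cite{Dahmani,BW}.
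\end{enumerate}
Suppose now that $\phi$ is not orbit equivalent to a suspension. Then $\Gamma$ is not virtually solvable \cite{Plante}, and the following hold.
\begin{enumerate}
\item[(J3)] In some finite regular cover, every Seifert piece is an oriented circle bundle over an orientable surface of negative Euler characteristic. It is a product if it has boundary.
\item[(J4)] The lifts of the pieces are quasi-isometrically embedded in $\M$ \cite[Theorem 1.1]{KL}.
\item[(J5)] Every JSJ torus is homotopic to a finite union of Birkhoff annuli \cite{Bar95b,BaF}. Thus a wall with stabilizer $A$ is $A$-equivariantly homotopic to a plane that projects in $\orb$ to a sequence $(L_j)_{j\in\Z}$ of distinct lozenges together with their corners. The lozenge $L_j$ has periodic corners $w_j$ and $w_{j+1}$, and $A$ acts nontrivially on the indices by translations.
\end{enumerate}

\section{Free homotopy classes of typical orbits}\label{sec:typical}

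In this section we fix a basic set $\Lambda$ that is not a single orbit, and we keep the notation of Section \ref{ss:basic}.

\subsection{Corners in a basic set}

A periodic point of $X$ is \emph{inner} if it is a limit of points of $X$ in each of its four open quadrants. Let $\cP$ be the set of inner points. We also call their projections inner orbits.

\begin{lemma}\label{lem:inner}
A periodic point $x\in X$ with $a\prec x\prec b$ for some $a,b\in X$ is inner. The set $\cP$ is dense in $X$, and the inner orbits form a large set.
\end{lemma}

\begin{proof}
By (B1), each of the four half-leaves of $x$ meets $X$. Powers of $g_x$ bring these points arbitrarily close to $x$, and (B1) then shows that $x$ is inner.

Take three periodic points of $X$ in one rectangle. Their leaves form a $3\times3$ grid, which lies in $X$ by (B1). Its diagonal gives $a,b\in X$ such that $R(a,b)$ meets $X$. All periodic points of $X\cap\Gamma R(a,b)$ are inner, and this set is open and dense in $X$.
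\end{proof}

In particular, every inner point lies in an arbitrarily small open rectangle $R(a,b)$ with $a,b\in\cP$.

\begin{proposition}\label{prop:extend}
Suppose that $\eta$ is defined on a subset of $\cP$ that is dense in $X$. Then $\eta$ is defined on all of $\cP$, it maps $\cP$ into $\cP$, and no inner point is a corner of a negative lozenge.
\end{proposition}

\begin{proof}
Let $x\in\cP$. Choose inner points $a_n,b_n\to x$ at which $\eta$ is defined, with $a_n\prec x\prec b_n$ and $a_{n+1},b_{n+1}\in R(a_n,b_n)$. Since $x$ lies in the lozenge $Q^+(a_1)$, the last assertion follows from Lemma \ref{lem:order}(3).

By Lemma \ref{lem:order}(1), the open rectangles $R(\eta a_n,\eta b_n)$ are strictly nested. Their intersection $I$ is a product of two compact intervals, possibly degenerate. Any two choices of sequences can be interlaced, so $I$ depends only on $x$. Hence $g_x$ preserves $I$ and fixes its vertices. No leaf contains two periodic points, so $I$ is a single periodic point $y$.

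If $x\prec z$, then $a_n\prec z$ and $b_n\prec z$ for large $n$. So $z\prec\eta a_n$ and $z\prec\eta b_n$, and $y\in R(\eta a_n,\eta b_n)\subset R(z,\eta b_n)$. Thus $z\prec y$. Conversely, if $z\prec y$, then $z\prec\eta a_n$ and $z\prec\eta b_n$ for large $n$. So $a_n\prec z$ and $b_n\prec z$, and $x\in R(a_n,z)$. This proves that $y=\eta x$.

Finally, $b_1\prec y\prec\eta b_1$. By (B2), both $y$ and $\eta b_1$ are in $X$, so $y$ is inner by Lemma \ref{lem:inner}.
\end{proof}

For each of the four quadrants, consider the set of inner points that are the corner of a lozenge in that quadrant. We call $\Lambda$ \emph{skewed} if these sets are dense in $X$ for two opposite quadrants.

\begin{proposition}\label{prop:nonskew}
If $\Lambda$ is not skewed, there is a large set $\cU$ in which no two distinct orbits are freely homotopic. Every periodic orbit freely homotopic to an element of $\cU$ lies in $\Lambda$.
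\end{proposition}

\begin{proof}
Let $\cU$ consist of the inner orbits whose lifts belong to none of the sets that fail to be dense. These sets are $\Gamma$-invariant, so $\cU$ is large. Let $x$ be a lift of an element of $\cU$.

If none of the four sets is dense, then $x$ is not a corner, and $\Fix(g_x)=\{x\}$ by Theorem \ref{thm:chain}. Otherwise we may assume that the northeast set is dense and the southwest set is not. Proposition \ref{prop:extend} and Theorem \ref{thm:chain} then give $\Fix(g_x)=\{\eta^jx:j\ge0\}\subset\cP$. For $j\ge1$, the point $\eta^jx$ is in the southwest set, so it does not project to an element of $\cU$.
\end{proof}

For the rest of this section, $\Lambda$ is skewed, and the orientations are chosen so that the two quadrants are northeast and southwest. We apply Proposition \ref{prop:extend} as it stands and with both orientations reversed. It shows that $\eta$ is a permutation of $\cP$, and that
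\begin{equation}\label{eq:fix}
\Fix(g_x)=\{\eta^jx:j\in\Z\}\qquad\text{for all }x\in\cP.
\end{equation}
So $\eta$ permutes the inner orbits, and the orbits freely homotopic to an inner orbit $\alpha$ are the $\eta^j\alpha$ with $j$ even.

For $a\prec b$ in $\cP$, the map $\eta^j$ is a bijection from $\cP\cap R(a,b)$ to $\cP\cap R(\eta^ja,\eta^jb)$. If $j$ is even, it preserves both the west-east order and the south-north order, by Lemma \ref{lem:order}.

\subsection{An intersection number}

For inner orbits $\gamma$ and $\alpha$, let $i(\gamma,\alpha)$ be the number of $\Gamma$-orbits of pairs $(c,x)\in\hat\gamma\times\hat\alpha$ such that $c\prec x$ or $x\prec c$. By Lemma \ref{lem:order}(1),
\begin{equation}\label{eq:invariance}
i(\eta\gamma,\eta\alpha)=i(\gamma,\alpha).
\end{equation}

\begin{lemma}\label{lem:upper}
For every $\gamma$ there is $C_\gamma$ such that $i(\gamma,\alpha)\le C_\gamma l(\alpha)$ for all $\alpha$.
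\end{lemma}

\begin{proof}
Fix $c\in\hat\gamma$. We must count the $\langle g_c\rangle$-orbits of points of $\hat\alpha$ in the two lozenges $Q^\pm(c)$. Remove from each closed lozenge small squares at the missing vertices, so small that $g_c^{\pm1}$ takes no point of one square into the other. What remains is compact and meets every $\langle g_c\rangle$-orbit in the lozenge. Now use \eqref{eq:compact}.
\end{proof}

The next lemma is a properness statement. The hypothesis on self-intersections rules out orbits that grow only by spiraling along the boundary of the basic set.

\begin{lemma}\label{lem:lower}
Let $\alpha_n\to\mu$ be inner orbits, and let $\gamma_n$ be pairwise distinct inner orbits with $i(\gamma_n,\gamma_n)$ bounded. Then $i(\gamma_n,\alpha_n)/l(\alpha_n)$ is unbounded.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\gamma_n$ converges in the Hausdorff topology. Let $Z$ be a minimal set of the flow in the limit, and let $z\in X$ be a lift of an orbit of $Z$. There are points $c_n\in\hat\gamma_n$ with $c_n\to z$. By recurrence, there are distinct elements $f_1,f_2,\ldots\in\Gamma$ with $f_kz\to z$.

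We claim that $Q^+(z)\cup Q^-(z)$ meets $X$. Suppose first that $Z$ is not a periodic orbit. By minimality, neither leaf of $z$ contains a periodic point, so no two of the points $f_kz$ share a leaf. Take three of them in one rectangle. One of the three, say $f_kz$, is neither the northernmost nor the easternmost. The stable leaf of the northernmost meets the unstable leaf of the easternmost in a point of $X\cap Q^+(f_kz)$. The claim follows in this case.

Suppose next that $z$ is periodic. After extraction, all the $c_n$ lie in the same open quadrant of $z$. If this is the northeast or the southwest quadrant, the claim holds. Suppose it is the northwest quadrant, the remaining case being symmetric. Given $N$, for large $n$ we have
\[
g_z^Nc_n\prec\dots\prec g_zc_n\prec c_n
\]
inside one rectangle around $z$. The rectangles $R(g_z^rc_n,c_n)$, for $1\le r\le N$, increase strictly in both directions. A nontrivial element fixing $c_n$ lengthens one side of such a rectangle and shortens the other. So the $N$ pairs $(g_z^rc_n,c_n)$ are inequivalent under $\Gamma$, and $i(\gamma_n,\gamma_n)\ge N$. This contradicts the hypothesis, and the claim is proved.

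Say that $Q^+(z)$ meets $X$. Choose a compact neighborhood $U$ of $z$ and an open rectangle $V$ meeting $X$ such that $u\prec v$ for all $(u,v)\in U\times\overline V$. By Lemma \ref{lem:order}(4), a $\Gamma$-orbit meets $U\times\overline V$ in at most $F$ points, for some $F$. We may assume that every $f_kz$ is in the interior of $U$.

Given $N$, the points $f_1c_n,\dots,f_Nc_n$ lie in $U$ for large $n$. They are also distinct for large $n$, because fixed points are isolated. Therefore
\[
i(\gamma_n,\alpha_n)\ge\frac NF\,\sharp(\hat\alpha_n\cap V).
\]
By \eqref{eq:conv}, $\liminf i(\gamma_n,\alpha_n)/l(\alpha_n)\ge N\hat\mu(V)/F$. Since $\hat\mu(V)>0$ and $N$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Symmetries of a skewed basic set}

Consider the group
\[
G=\{j\in\Z: l(\eta^jx)=l(x)\text{ for all }x\in\cP\}.
\]

\begin{lemma}\label{lem:gibbs}
Let $j\in\Z$. If there are inner orbits $\alpha_n$ with $\alpha_n\to\mu$ and $\eta^j\alpha_n\to\mu$, then $j\in G$.
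\end{lemma}

\begin{proof}
Let $x\in\cP$, and put $g=g_x$. Choose $R=R(a,b)$ containing $x$, with $a,b\in\cP$, and put $R'=R(\eta^ja,\eta^jb)$. With $\beta_n=\eta^j\alpha_n$, we have for every $r\ge0$
\[
\sharp(\hat\alpha_n\cap R\cap g^rR)=\sharp(\hat\beta_n\cap R'\cap g^rR').
\]
By \eqref{eq:conv}, the case $r=0$ shows that $l(\beta_n)/l(\alpha_n)$ converges to some $\lambda\in(0,\infty)$. The general case then gives $\hat\mu(R\cap g^rR)=\lambda\,\hat\mu(R'\cap g^rR')$. Now $\eta^jx\in R'$ and $g=g_{\eta^jx}^{\pm1}$. Letting $r\to\infty$ in \eqref{eq:gibbs}, we get $l(x)=l(\eta^jx)$.
\end{proof}

We say that the skewed basic set $\Lambda$ is of \emph{finite type} if every inner orbit is fixed by some nonzero power of $\eta$. If $G\neq\{0\}$, then $\Lambda$ is of finite type, since only finitely many orbits have a given period.

Let $G_0$ be the set of even integers $j$ such that $\eta^j$ agrees with an element of $\Gamma$ on a nonempty open subset of $\cP$. This is a group, because $\eta$ commutes with $\Gamma$ and any two such open sets have translates that meet.

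\begin{lemma}\label{lem:two}
Suppose that $\Lambda$ is of finite type, and let $a\prec b$ be in $\cP$.
\begin{enumerate}
\item Let $j$ be even and $f\in\Gamma$. If $\eta^j$ and $f$ agree at two distinct points of $\cP\cap R(a,b)$, then they agree at every inner point of the open rectangle spanned by these two. In particular, $j\in G_0$.
\item There is an even $j>0$ such that $\eta^j$ agrees with an element of $\Gamma$ on $\cP\cap R(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S$ be the open rectangle spanned by the two points. It meets $\cP$. The map $\theta=f^{-1}\eta^j$ permutes $\cP\cap S$ and preserves the west-east order, which is a total order on this set. Each $\theta$-orbit lies in $S$ and projects to finitely many periodic orbits, so it is finite. An order preserving permutation with finite orbits is the identity.

(2) By Lemma \ref{lem:upper} and the finite type assumption, the pairs $(\eta^{2n}a,\eta^{2n}b)$ lie in finitely many $\Gamma$-orbits. So $\eta^j$ agrees at $a$ and $b$ with an element of $\Gamma$, for some even $j>0$. Apply (1) in a slightly larger rectangle.
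\end{proof}

Thus $G_0=m\Z$ with $m>0$ when $\Lambda$ is of finite type. The inner orbits fixed by $\eta^m$ then form a large set, and $m\in G$ by Lemma \ref{lem:gibbs}.

We can now prove the main result of this section.

\begin{theorem}\label{thm:key}
There is a large set $\cU$ of inner orbits such that, if $\alpha\in\cU$ and $\eta^j\alpha\in\cU$, then $j\in G$.
\end{theorem}

\begin{proof}
Otherwise there are $j_n\notin G$ and inner orbits $\alpha_n\to\mu$ with $\beta_n=\eta^{j_n}\alpha_n\to\mu$. Exchanging $\alpha_n$ and $\beta_n$ if necessary, we may assume that $l(\beta_n)\le l(\alpha_n)$.

If $\Lambda$ is of finite type, then $\eta^m\alpha_n=\alpha_n$ for large $n$, so we may reduce $j_n$ modulo $m$. After extraction, $j_n$ is constant, which contradicts Lemma \ref{lem:gibbs}.

If $\Lambda$ is not of finite type, choose an inner orbit $\gamma$ whose $\eta$-orbit is infinite. By Lemma \ref{lem:gibbs}, we may assume that the $j_n$ are distinct. Then so are the orbits $\gamma_n=\eta^{-j_n}\gamma$. By \eqref{eq:invariance} and Lemma \ref{lem:upper},
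\[
i(\gamma_n,\gamma_n)=i(\gamma,\gamma)<\infty,\qquad
i(\gamma_n,\alpha_n)=i(\gamma,\beta_n)\le C_\gamma l(\alpha_n).
\]
This contradicts Lemma \ref{lem:lower}.
\end{proof}

If $\Lambda$ is skewed of finite type, we define
\begin{equation}\label{eq:k}
J=\{j\in G: j\text{ even},\ 0\le j<m\},\qquad k_\Lambda=\sharp J.
\end{equation}
For every other basic set we put $k_\Lambda=1$.

\begin{proposition}\label{prop:seifert}
If $\Lambda$ is skewed of finite type, then $M$ has a Seifert piece. If moreover $\Lambda=M$, then $M$ is Seifert fibered.
\end{proposition}

\begin{proof}
Suppose that $\eta^m=f$ on a nonempty open subset of $\cP$, and take $x\prec x'$ in this subset. Then $f\ne1$. Also $f$ commutes with $g_x$ and $g_{x'}$, because $g_{fx}=g_{\eta^mx}=g_x$, and likewise for $x'$.

If $g_x$ and $g_{x'}$ commuted, then $g_{x'}x=\eta^jx$ for some $j$, by \eqref{eq:fix}. The lozenges $Q^+(x)$ and $Q^+(\eta^jx)$ would both contain $x'$, which forces $j=0$. So $g_{x'}$ would fix the pair $(x,x')$, contrary to Lemma \ref{lem:order}(4). The centralizer of $f$ is therefore nonabelian, and (J1) applies.

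If $\Lambda=M$, then $\orb$ is covered by the translates of finitely many open rectangles $R(a,b)$ with $a,b\in\cP$. By Lemma \ref{lem:two}(2), a single power $\eta^j$ with $j>0$ agrees on each of them with an element of $\Gamma$. Since $\cP$ is dense and $\orb$ is connected, this element is the same for all the rectangles. It is nontrivial, and it is central because $\eta$ commutes with $\Gamma$. By (J1), $M$ is Seifert fibered.
\end{proof}

\section{Growth of the period along strings}\label{sec:strings}

In this section, $\phi$ is not orbit equivalent to a suspension, and the Seifert pieces of $M$ are as in (J3). We fix a periodic point $x$ and put $g=g_x$. Unless we say otherwise, constants do not depend on $x$. We treat the three types of classes in turn.

\subsection{Classes of Seifert type}

We start with an analogue of the bound on the number of disjoint simple closed geodesics on a surface.

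\begin{lemma}\label{lem:packing}
There is $C$ such that a family of periodic orbits whose lifts contain no pair $y\prec y'$ has at most $C$ members.
\end{lemma}

\begin{proof}
By compactness of $M$, there are rectangles $B_1,\dots,B_r$ with union $B$, and a finite set $F\subset\Gamma$, with the following properties. Every orbit has a lift in $B$. For every periodic $y\in B$, we can write $g_y^{-1}=u_n\cdots u_1$ with $u_i\in F$ and $u_i\cdots u_1y\in B$ for all $i$. To see the latter, follow the orbit in steps of length at most $1$, and move it back to a compact subset of $\M$ after each step.

Enlarge each $B_k$ to a rectangle $B_k^+$ containing it in its interior, and identify $B_k^+$ with $[0,1]^2$ with the sup metric. Choose $\eps>0$ such that, whenever $y\in B_k$, $u\in F$ and $uy\in B_{k'}$, the element $u$ maps the closed $\eps$-ball about $y$ into $B_{k'}^+$.

We may assume that the family is finite. Let $S$ be the set of its lifts. Each finite set $S\cap B_k^+$ is totally ordered from northwest to southeast. A point $y'$ is the successor of $y$ exactly when it is southeast of $y$ and the rectangle they span contains no other point of $S$. At most $1+2/\eps$ points of $S\cap B_k$ have no successor within distance $\eps$. So it suffices to show that each orbit of the family has a lift of this kind in some $B_k$.

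Suppose that one orbit has none. Take a lift $y\in B_k$ of it, with successor $y'$. By induction on $i$, the point $u_i\cdots u_1y'$ is the successor of $u_i\cdots u_1y$, and hence lies within $\eps$ of it. For $i=n$, we find that $g_y$ fixes $y'$. It then fixes all four vertices of the rectangle spanned by $y$ and $y'$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:finite}
If $g$ lies in a subgroup $A\cong\Z^2$, then its class contains finitely many orbits.
\end{lemma}

\begin{proof}
Otherwise $\Fix(g)$ contains a string $x_i=\eta^ix_0$, $i\ge0$, that projects to distinct orbits. Extend it backwards as far as possible.

Suppose that no point of the extended string is a corner of a negative lozenge. By Theorem \ref{thm:chain}, the string is all of $\Fix(g)$. An element of $A\smallsetminus\langle g\rangle$ permutes it without fixed points and commutes with $\eta$, so it shifts the string. The string then projects to finitely many orbits, a contradiction.

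We may therefore reindex so that $x_0$ is a corner of a negative lozenge. Suppose that $ux_i\prec u'x_{i'}$ for some $u,u'\in\Gamma$ and $i,i'\ge0$. Applying $\eta^{-\min(i,i')}$, we find a translate of $x_0$ in a positive lozenge. This contradicts Lemma \ref{lem:order}(3). So there is no such pair, and Lemma \ref{lem:packing} gives a contradiction.
\end{proof}

\begin{proposition}\label{prop:typeS}
A class of Seifert type contains at most $C$ orbits.
\end{proposition}

\begin{proof}
Each such class is finite by Lemma \ref{lem:finite}, so we may ignore finitely many of them. By (S1), we may assume that $\Fix(g)$ is a string. It is bi-infinite, since an element of the centralizer of $g$ shifts it.

Suppose that $g$ lies in the stabilizer $A$ of a wall. Every element of $A\smallsetminus\langle g\rangle$ shifts the string, and so has no fixed point. Thus $A$ determines $g$ up to inversion, and this case accounts for finitely many classes.

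Otherwise $g$ preserves a lift $P$ of a Seifert piece and no wall. Then $P$ is the only vertex fixed by $g$ in the tree dual to the walls, so the orbit $x$ meets $P$. Let $f$ be the element that represents the fiber of $P$. Ignoring finitely many more classes, we have $g\neq f^{\pm1}$. Since $f$ has no roots in the group of the piece, $f\notin\langle g\rangle$. So $f$ shifts the string by some $k\ne0$, and the class has at most $|k|$ orbits. Finally, $f$ moves the points of $P$ a uniformly bounded distance, so $a_0|k|\le\dist(x,fx)\le C$ by (S2).
\end{proof}

\subsection{Classes of hyperbolic type}

Let $d$ be a word metric on $\Gamma$, and let $\hat d\le d$ be the relative metric associated with (J2). Osin \cite[Theorems 3.26 and 4.25]{Osin} proved that there are $\nu,\tau>0$ with the following properties.
\begin{itemize}
\item In a $\hat d$-geodesic triangle, each vertex on one side is at $d$-distance at most $\nu$ from a vertex on one of the other two sides.
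\item If an element $f$ of infinite order is not conjugate into a peripheral subgroup, then $\hat d(a,f^Na)\ge N\tau$ for all $a\in\Gamma$ and $N\ge1$.
\end{itemize}
Repeated bisection and the first property give the following. If a path of $d$-length at most $2^n$ joins $a$ to $b$, then every vertex of a $\hat d$-geodesic $[a,b]$ is at $d$-distance at most $n\nu$ from the path. This is the familiar argument for exponential divergence; compare \cite{Sisto}.

\begin{proposition}\label{prop:typeH}
Suppose that $g$ is of hyperbolic type. If $y,y'\in\Fix(g)$ have periods at most $t$, where $t\ge2$, then $\dist(y,y')\le C\log t$.
\end{proposition}

\begin{proof}
Up to bounded error, we may replace the two orbits by $g$-invariant paths $c,c'$ in the Cayley graph, with at most $L=Ct$ edges per period. Let $a\in c$ and $a'\in c'$ realize the distance $D=d(c,c')$. Let $N$ be the least integer with $N\tau\ge2D+4\nu+4$.

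Consider a $\hat d$-geodesic quadrilateral with vertices $a,g^Na,g^Na',a'$. A middle vertex $v$ of $[a,g^Na]$ is at $d$-distance at most $2\nu$ from a vertex $v'$ on another side. Now $v$ is at $\hat d$-distance more than $D+2\nu$ from both $a$ and $g^Na$, while the sides $[a,a']$ and $[g^Na,g^Na']$ have length at most $D$. So $v'$ lies on $[a',g^Na']$.

By bisection, both $d(v,c)$ and $d(v',c')$ are at most $\nu\lceil\log_2(NL)\rceil$. Since $N\le C(D+1)$, we obtain
\[
D\le C\log(D+2)+C\log t,
\]
and hence $D\le C\log t$.
\end{proof}

\subsection{Classes of graph type}

Suppose now that $g$ is of graph type. It translates an axis in the tree dual to the walls. Let $(W_s)_{s\in\Z}$ be the walls along this axis, with $gW_s=W_{s+q}$ and $q\ge1$. The lifted piece $P_s$ between $W_s$ and $W_{s+1}$ is Seifert fibered.

The upper bound is a linear estimate of conjugator length. Much more general estimates of this kind are in \cite{AB}, but a direct proof is short.

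\begin{proposition}\label{prop:typeG}
If $y,y'\in\Fix(g)$ have periods at most $t$, where $t\ge2$, then $\dist(y,y')\le Ct$.
\end{proposition}

\begin{proof}
The orbit $y$ meets $W_0$ at a point $p$. Its arcs from $p$ to $gp$ and to $g^{-1}p$ meet $W_1$ and $W_{-1}$ respectively. So $p$ is within $Ct$ of both walls. By (J4), this also holds for the path metrics of $P_0$ and $P_{-1}$.

Up to a uniform bi-Lipschitz map, $P_0=H\times\R$, where $H$ is the universal cover of a compact hyperbolic surface with geodesic boundary. The walls $W_0$ and $W_1$ lie over boundary lines $\ell_0$ and $\ell_1$. The nearest point projection to $\ell_0$ is $1$-Lipschitz, and it maps $\ell_1$ to an interval of uniformly bounded length. So the coordinate $\lambda(p)\in\ell_0$ of $p$ lies in an interval of length $Ct$ that depends only on the walls and on $t$. The same holds for the coordinate $\lambda'(p)$ defined by $P_{-1}$.

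The fibers of $P_0$ and $P_{-1}$ are not parallel in $W_0$, and there are finitely many JSJ tori. Hence $(\lambda,\lambda')\colon W_0\to\R^2$ is a uniform quasi-isometry. Applying the above to $y'$ as well, we see that the two orbits meet $W_0$ at points at most $Ct$ apart.
\end{proof}

The converse estimate uses the dynamics. The idea is that a power of $\eta$ acts like the fiber inside each piece, so the period grows only through twisting along the tori.

\begin{proposition}\label{prop:linear}
Let $x_i=\eta^ix$, $i\ge0$, be an infinite string. There are an even integer $k>0$ and a constant $C$, both depending on $x$, such that $l(x_{kn})\le Cn$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Let $A_s$ be the stabilizer of $W_s$. Let $L_{s,j}$ and $w_{s,j}$ be the lozenges and corners given by (J5), chosen equivariantly under $g$.

\smallskip\noindent\textbf{Step 1.} \emph{We can index them so that $w_{s,j+1}=\eta w_{s,j}$ for all $j$, and $x_i\in L_{s,i}$ for all $i\ge0$.}

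The two ends of the orbit $x_0$ go infinitely far from $W_s$ on opposite sides, so this orbit meets the plane in (J5). It is not one of the corners, since no nontrivial power of $g$ lies in $A_s$. So we may assume that $x_0\in L_{s,0}$. This lozenge is positive by Lemma \ref{lem:order}(3), and we choose the direction of indexing so that $w_{s,1}=\eta w_{s,0}$.

Suppose that $x_i\in L_{s,i}=Q^-(w_{s,i+1})$. Then $w_{s,i+1}$ lies in the lozenge $Q^+(x_i)=Q^-(x_{i+1})$. By Lemma \ref{lem:order}(3), the next lozenge $L_{s,i+1}$ is positive. It therefore equals $Q^+(w_{s,i+1})$, which contains $x_{i+1}$. This proves the claim for nonnegative indices. The action of $A_s$ gives it for all $j$.

\smallskip\noindent\textbf{Step 2.} \emph{The closure $K_s$ of $L_{s,0}\cap L_{s+1,0}$ is compact.}

First, $w_{s,0}\ne w_{s+1,0}$. Otherwise the two strings coincide, and $\langle A_s,A_{s+1}\rangle$ acts on them by translations with cyclic kernel. This group would be solvable, whereas it contains a nonabelian free group.

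Suppose that a sequence $y_n$ in the intersection leaves every compact set. After extraction, it converges monotonically to a missing vertex of $L_{s,0}$, say the southeast one. It then converges to the southeast vertex of $L_{s+1,0}$ as well. The points $\fs(y_n)\cap\fu(y_1)$ converge to a point on the southern side of each lozenge. So $w_{s,0}$ and $w_{s+1,0}$ share a leaf, which is impossible.

\smallskip\noindent\textbf{Step 3.} \emph{The fiber $f\in A_s\cap A_{s+1}$ of $P_s$ shifts both strings by the same nonzero amount.}

Let $r$ and $r'$ be the two shifts. Replacing $f$ by its inverse if necessary, assume that $r\ge0$. For $n\ge0$, the lozenge $L_{s,rn}$ meets $L_{s+1,rn}$ by Step 1, and it meets $L_{s+1,r'n}=f^nL_{s+1,0}$. But a lozenge cannot meet both $L_{s+1,j}$ and $L_{s+1,j'}$ with $j'\ge j+2$. Indeed, its product structure would give an unstable leaf meeting both $\fs(w_{s+1,j})$ and $\fs(w_{s+1,j+2})$, contrary to (S2). Hence $r=r'$.

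If $r=0$, then $f$ fixes the corners of $L_{s,0}$ and preserves $K_s$. This is impossible, because the $f$-orbit of $x_0$ would then converge to a missing vertex.

\smallskip\noindent\textbf{Step 4.} \emph{The estimate.}

Choose an even $k>0$ and, for each $s$, a power $f_s$ of the fiber of $P_s$ that shifts by $k$. Then $f_{s+q}=gf_sg^{-1}$. The element $e_s=f_s^{-1}f_{s-1}\in A_s$ fixes the corners of $L_{s,0}$. Fix $n\ge1$ and put $y_s=f_s^{-n}x_{kn}$. Then
\[
y_s\in L_{s,0}\cap L_{s+1,0},\qquad y_s=e_s^ny_{s-1}.
\]
By Step 2, the points $y_{s-1}$ and $y_s$ avoid two small squares at the missing vertices of $L_{s,0}$, and these squares do not depend on $n$. One square is forward invariant under $e_s$ and the other is backward invariant. So all the points $e_s^iy_{s-1}$, $0\le i\le n$, avoid both squares. They lie in a compact set independent of $n$.

Choose a continuous section $\sigma\colon\orb\to\M$, and define $T$ by $u\sigma(y)=\phi^{T(u,y)}\sigma(uy)$ for $u\in\Gamma$. The function $T$ is continuous in $y$, and it satisfies
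\[
T(uu',y)=T(u,u'y)+T(u',y),\qquad T(g_y,y)=l(y).
\]
By the previous paragraph, $|T(e_s^n,y_{s-1})|\le Cn$ for $1\le s\le q$. Since $g_{y_0}=f_0^{-n}gf_0^n$, we have $e_q^n\cdots e_1^n=f_q^{-n}f_0^n=gg_{y_0}^{-1}$. Therefore
\[
l(x_{kn})=l(y_0)=T(g,y_0)-\sum_{s=1}^qT(e_s^n,y_{s-1})\le Cn.\qedhere
\]
\end{proof}

\section{Consequences for counting}\label{sec:counting}

We no longer assume that $M=M_0$.

\subsection{Orbits in one free homotopy class}

\begin{proof}[Proof of Theorems \ref{C} and \ref{D}]
If $\phi$ is orbit equivalent to a suspension, there are no lozenges and each class contains a single orbit. Assume that this is not the case.

Let $M'\to M$ be a regular cover of finite degree $D$ that factors through $M_0$ and satisfies (J3). Let $\alpha'$ be a lift of $\alpha$. Every orbit freely homotopic to $\alpha$ has a lift freely homotopic to $\alpha'$, so
\[
N_\alpha(t)\le N_{\alpha'}(Dt).
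\]
If $M=M_0$, then $\alpha$ and $\alpha'$ have the same type. Moreover, by Theorem \ref{thm:chain}, every orbit in the class of $\alpha'$ then projects to an orbit in the class of $\alpha$, so $N_{\alpha'}(t)\le DN_\alpha(t)$. It therefore suffices to work in $M'$.

Proposition \ref{prop:typeS} deals with classes of Seifert type. For the other types, (S1) reduces the upper bound to counting the points of period at most $t$ in one string. If $x_i$ and $x_j$ are two such points, then $a_0|i-j|\le\dist(x_i,x_j)$ by (S2). This is at most $C\log t$ for hyperbolic type, by Proposition \ref{prop:typeH}, and at most $Ct$ for graph type, by Proposition \ref{prop:typeG}. This proves Theorem \ref{C}.

An infinite class is not of Seifert type. It gives a string $(x_i)_{i\ge0}$ whose terms of even index project to distinct orbits of the class. The logarithmic lower bound follows from (S3). For graph type, the linear lower bound follows from Proposition \ref{prop:linear}.
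\end{proof}

\subsection{The number of conjugacy classes}

For each basic set $\Lambda\subset M$, fix a basic set $\Lambda_0\subset M_0$ above it. Let $d_\Lambda$ be the degree of the covering $\Lambda_0\to\Lambda$, and put $k_\Lambda=k_{\Lambda_0}$. The objects $\cP$, $\eta$, $G$, $m$ and $J$ now refer to $\Lambda_0$. One more estimate is needed, to show that few orbits are symmetric.

\begin{lemma}\label{lem:symmetric}
Suppose that $\Lambda_0$ is skewed of finite type. Let $R=R(a,b)$ with $a,b\in\cP$, and let $j$ be even and not divisible by $m$. The number of $x\in\cP\cap R$ with $l(x)\le t$ and $\eta^jx\in\Gamma x$ is $O(e^{2ht/3})$.
\end{lemma}

\begin{proof}
Given $f\in\Gamma$, at most one $x\in\cP\cap R$ satisfies $\eta^jx=fx$. Indeed, suppose there are two. Since $\eta^j$ preserves their relative position, $f$ preserves both orientations, so $f\in\Gamma_0$. Lemma \ref{lem:two}(1) then shows that $m$ divides $j$.

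Let $K\subset\M$ be a compact set whose projection contains $R$ and $R(\eta^ja,\eta^jb)$. If $\eta^jx=fx$, then the orbit $x$ meets both $K$ and $f^{-1}K$. Replacing $f$ by $fg_x^n$ for a suitable $n$, we may assume that an orbit segment of length at most $t/2$ joins these two sets.

It remains to count the elements $f$ with this property. Let $\eps>0$. By the definition of entropy, $K$ is covered by $O(e^{(h+\eps)t/2})$ sets, on each of which the forward orbit segments of length $t/2$ stay within distance $1$ of each other. The same holds for backward segments. The $1$-neighborhood of one segment meets $O(t)$ translates of $K$. So there are $O(te^{(h+\eps)t/2})$ such elements $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The last two assertions follow from Proposition \ref{prop:seifert}. Call a set of periodic orbits \emph{negligible} if it has $O(e^{(h-\delta)t})$ elements of period at most $t$, for some $\delta>0$.

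For each $\Lambda_0$ that is not a single orbit, let $\cU$ be the large set given by Proposition \ref{prop:nonskew} or Theorem \ref{thm:key}. In the finite type case, shrink $\cU$ so that each of its orbits is fixed by $\eta^m$ and has a lift in a fixed open rectangle $R=R(a,b)$, with $a,b\in\cP$. Let $\cE_1$ consist of the basic sets of $M$ that are single orbits, and of the untwisted orbits in each other basic set $\Lambda$ that have a lift in $\Lambda_0$ outside $\cU$. By Theorem \ref{thm:kifer}, $\cE_1$ is negligible.

Let $\alpha\subset\Lambda$ be untwisted and not in $\cE_1$, and let $\alpha_0\subset\Lambda_0$ be a lift of it. Suppose that $\beta\notin\cE_1$ is freely homotopic to $\alpha$. Lifting the homotopy gives a lift $\beta_0$ freely homotopic to $\alpha_0$. By Proposition \ref{prop:nonskew} or \eqref{eq:fix}, $\beta_0$ lies in $\Lambda_0$, and hence in $\cU$.

If $\Lambda_0$ is not skewed, or is skewed but not of finite type, it follows that $\beta_0=\alpha_0$. If it is of finite type, then $\beta_0=\eta^j\alpha_0$ for some $j\in J$. In all cases, the class of $\alpha$ has at most $k_\Lambda$ orbits outside $\cE_1$. They lie in $\Lambda$ and have the same period.

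Let $\cE_2$ be the set of such $\alpha$ whose class has fewer than $k_\Lambda$ orbits outside $\cE_1$. If $\alpha\in\cE_2$, then $\Lambda_0$ is of finite type, and one of the following holds.
\begin{itemize}
\item Some $\eta^j\alpha_0$ with $j\in J$ covers an orbit of $M$ twice.
\item Some $\eta^j\alpha_0$ with $j\in J$ projects to an element of $\cE_1$.
\item There are $j<j'$ in $J$ such that $\eta^j\alpha_0$ lies in $\cU$ and has the same projection as $\eta^{j'}\alpha_0$.
\end{itemize}
The orbit $\eta^j\alpha_0$ has the same period as $\alpha$, and together with $j$ it determines $\alpha$. The first case therefore contributes $O(e^{ht/2})$ orbits of period at most $t$, and the second contributes a negligible set. The third contributes $O(e^{2ht/3})$ orbits, by Lemma \ref{lem:symmetric} applied to $j'-j$. So $\cE_2$ is negligible.

Finally, let $\cE_3$ be the set of remaining untwisted orbits that are not shortest in their class. Each is freely homotopic to a shorter element of $\cE_1$, and a class contains at most $\max_\Lambda k_\Lambda$ of them. So $\cE_3$ is negligible too. For an orbit outside $\cE_1$, membership in $\cE_2\cup\cE_3$ depends only on its class. Hence $\cE=\cE_1\cup\cE_2\cup\cE_3$ has the required property.
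\end{proof}

\begin{theorem}\label{thm:precise}
For every Anosov flow on a closed $3$-manifold, there is $\delta>0$ such that
\begin{equation}\label{eq:precise}
\sharp\Conj(t)=\pi(t)-\sum_\Lambda\frac1{d_\Lambda}\Bigl(1-\frac1{k_\Lambda}\Bigr)\pi_{\Lambda_0}(t)+O(e^{(h-\delta)t}).
\end{equation}
If the basic sets of entropy $h$ are topologically mixing, then
\[
\sharp\Conj(t)\sim\frac{e^{ht}}{ht}\sum_{\Lambda:\,h_\Lambda=h}\left(1-\frac1{d_\Lambda}\Bigl(1-\frac1{k_\Lambda}\Bigr)\right).
\]
\end{theorem}

\begin{proof}
Let $\pi_\Lambda^+(t)$ be the number of untwisted orbits in $\Lambda$ of period at most $t$. By Lemma \ref{lem:twisted} and Theorem \ref{B},
\begin{equation}\label{eq:untwisted}
\sharp\Conj(t)=\sum_\Lambda\Bigl(\pi_\Lambda(t)-\pi_\Lambda^+(t)+\frac{\pi_\Lambda^+(t)}{k_\Lambda}\Bigr)+O(e^{(h-\delta)t}).
\end{equation}
An untwisted orbit of $\Lambda$ has $d_\Lambda$ lifts in $\Lambda_0$, all of the same period. Every other orbit of $\Lambda_0$ covers a twisted orbit twice. So $\pi_{\Lambda_0}(t)=d_\Lambda\pi_\Lambda^+(t)+O(e^{ht/2})$, which gives \eqref{eq:precise}.

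A basic set is mixing exactly when its periods do not lie in a discrete subgroup of $\R$ \cite{Bowen}. So $\Lambda_0$ is mixing whenever $\Lambda$ is. The second formula now follows from the prime orbit theorem \cite{PP}, applied to $\Lambda$ and to $\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Since $\pi(t)\asymp e^{ht}/t$, formula \eqref{eq:untwisted} gives $\sharp\Conj(t)\asymp e^{ht}/t$. Under the hypotheses of (1), every $k_\Lambda$ equals $1$ by Theorem \ref{B}, and (1) follows from \eqref{eq:precise}.

If $\phi$ is mixing, then $\Lambda=M$, $\Lambda_0=M_0$ and $d_\Lambda=d_0$. Theorem \ref{thm:precise} gives the asymptotic formula in (2), with $k=k_M$. Tsujii and Zhang \cite[Theorem 1.2]{TZ} proved that $\pi(t)=\li(e^{ht})+O(e^{(h-\delta)t})$, for some $\delta>0$, for every $C^\infty$ mixing Anosov flow on a closed $3$-manifold. Applying this on $M$ and on $M_0$ in \eqref{eq:precise} gives the last assertion.
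\end{proof}

\begin{rem}\label{rem:sharp}
The following examples show that the results are sharp.

(1) Consider a $k$-fold fiberwise cover of the geodesic flow of a closed orientable hyperbolic surface. Here $\eta^{2}$ is one full turn along the fiber of the unit tangent bundle. So $G=\Z$ and $m=2k$, and $c=1/k$ by \eqref{eq:k}.

(2) The Handel--Thurston flows on graph manifolds are $\R$-covered \cite{Bar96}. In their orientable covers, every periodic orbit that is not of Seifert type has an infinite class, and such orbits exist \cite[Theorem 4.2 and the proof of Theorem 4.1]{BF}. By Theorem \ref{D}, the bound $Ct$ in Theorem \ref{C} is attained.

(3) For Fenley's flows on hyperbolic manifolds \cite{Fen94}, with $M=M_0$, the class of every periodic orbit is infinite, so the bound $C\log t$ is attained. Moreover, by (S3), each of these classes contains a second orbit whose period is at most $C$ times the least one. Hence $\pi(t)-\sharp\Conj(t)\ge\sharp\Conj(t/C)$. The error term in Theorem \ref{A}(1) therefore cannot be made subexponential.
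\end{rem}

\end{document}
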